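\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\clo}[1]{Cl(#1)}
\newcommand{\bd}[1]{Bd(#1)}
\newcommand{\Real}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb{S}^{2}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}

\title{A torsion-free group which does not act on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a non-trivial, finitely presented, torsion-free group
which has no non-trivial action by homeomorphisms on the plane or on
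the two-sphere. This answers a question of Mann. The group can be
chosen to have no non-trivial action on any connected surface of
finite genus.
\end{abstract}
\maketitle

\section{Introduction}

An \emph{action} of a group $G$ on a topological space $X$ is a
homomorphism
\begin{equation*}
    G \to \mathrm{Homeo}(X).
\end{equation*}
It is \emph{faithful} if this homomorphism is injective, and
\emph{trivial} if its image is reduced to the identity. When $X$ is a
manifold, the finite subgroups of $G$ provide obstructions to the
existence of a faithful action. By a theorem of Ker\'ekj\'art\'o
\cite{Ker19}, a finite group of homeomorphisms of the sphere $\Sph$ is
isomorphic to a subgroup of $O(3)$, and torsion has been used in the
same spirit in all dimensions (see for instance \cite{BV11}).

For torsion-free groups, obstructions are well known in dimension one,
where they come from the order of the line. Thus Witte \cite{Wit94}
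proved that every action on the circle of a subgroup of finite index in
$SL_{n}(\Z)$, $n \ge 3$, has finite image. In dimension two, Mann asked
the following question, which is recorded in the introduction of
\cite{BW23}: \emph{is there a finitely generated, torsion-free group
which does not act on the plane by homeomorphisms?}

Examples are known when further conditions are imposed on the action.
Calegari \cite{Cal04} showed that a finitely generated group of
orientation-preserving $C^{1}$ diffeomorphisms of the plane with a
bounded orbit is circularly orderable. Le~Roux \cite{LeR11} found
torsion-free groups which cannot act \emph{freely} on the plane. Brown,
Fisher and Hurtado \cite{BFH22} proved that $C^{2}$ actions on closed
surfaces of cocompact lattices in $SL_{n}(\Real)$, $n \ge 4$, have
finite image. On the other hand, the one-dimensional obstruction does
not survive for homeomorphisms: Hyde \cite{Hyd19} showed that the group
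of homeomorphisms of the disc which are the identity on the boundary is
not left-orderable. As far as we know, no countable torsion-free group
had been shown not to embed in the homeomorphism group of the plane, or
of any other surface. We prove:

\begin{thm}\label{thm:Main}
There exists a non-trivial, finitely presented, torsion-free group all
of whose actions on the sphere $\Sph$ are trivial.
\end{thm}

An action on the plane extends to the sphere, so Theorem~\ref{thm:Main}
answers Mann's question. Nothing is assumed about the regularity of the
action, its orbits or its invariant measures. We shall deduce that
every finitely presented torsion-free group embeds in another one which
has no non-trivial action on any connected surface of finite genus,
compact or not (Corollary~\ref{cor:surfaces}).

The starting point is the method used by Kolev and P\'erou\`eme
\cite{KP98} for recurrent homeomorphisms of the sphere. They observe
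that recurrence passes to the prime ends of an invariant domain. A
fixed point in the domain provides a lift to the universal cover, a
one-dimensional argument shows that this lift is the identity on the
ideal boundary, and it follows that the boundary of the domain is fixed
pointwise. We apply this scheme to groups, and replace recurrence by
the property of having no non-trivial action on the circle. The idea of
producing circle actions from planar ones, by means of prime ends and
circles at infinity, is also at the heart of \cite{Cal04}. What is new
here is the use we make of it. Two commuting groups with this property
behave as if they were acting on a line: the components of their
supports are nested or disjoint. Moreover, a finitely presented group
with this property is cocompact on each component of its support. These
two facts allow us to conclude with a cyclic argument in the style of
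Higman \cite{Hig51} and Witte \cite{Wit94}.

Section 2 recalls what we need about ideal boundaries and establishes
the two facts just mentioned. The group is constructed in section 3,
where Theorem~\ref{thm:Main} is proved. Other surfaces are treated in
section 4.


\section{Prime ends}

A \emph{domain} is a non-empty, connected, open subset of $\Sph$. We
write $\clo{X}$ and $\bd{X}$ for the closure and the boundary of a set
$X \subset \Sph$. If a group $G$ acts on $\Sph$, then $\Fix(G)$ is the
set of points fixed by all its elements, and the open set
\begin{equation*}
    \Supp(G) = \Sph \setminus \Fix(G)
\end{equation*}
is its \emph{support}. Actions are not assumed to be faithful, but we
use the same letter for an element of $G$ and for the homeomorphism
that it defines.

Let $U$ be a domain. For each component $C$ of $\Sph \setminus U$, the
set $\Sph \setminus C$ is a simply connected domain, and $\bd{U}$ is
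the union of the sets $\bd{C}$. By collapsing each of these components
to a point, we obtain the \emph{end compactification} $U^{*}$ of $U$.
It is a sphere, in which the set of ends $U^{*} \setminus U$ is compact
and totally disconnected, and each homeomorphism of $U$ extends to
$U^{*}$ (see \cite{Ric63}).

Two other ideal boundaries will be used. The first one is the circle of
prime ends. For the following statement, see \cite{Mat82} and section 2
of \cite{KP98}.

\begin{thm}\label{thm:prime}
Let $V$ be a simply connected domain whose complement has more than one
point. The group of homeomorphisms of $\Sph$ which preserve $V$ acts on
the circle of prime ends of $V$. A homeomorphism which induces the
identity on this circle is the identity on $\bd{V}$.
\end{thm}

The second one is Nielsen's circle at infinity, which exists also for
surfaces of infinite type.

\begin{thm}[\cite{CC15}]\label{thm:Nielsen}
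Let $U$ be a domain whose fundamental group is not abelian. Then $U$
has a complete hyperbolic metric such that every lift of a
homeomorphism of $U$ to the universal cover $\tilde{U} = \mathbb{H}^{2}$
extends to a homeomorphism of the closed disc
$\mathbb{H}^{2} \cup \partial\mathbb{H}^{2}$.
\end{thm}

Brown and Kister \cite{BK84} proved that if $f$ is an
orientation-preserving homeomorphism of $\Sph$, then each component of
$\Sph \setminus \Fix(f)$ is invariant under $f$. For $f \in G$, a
component of $\Supp(G)$ either lies in $\Fix(f)$ or contains a
component of $\Sph \setminus \Fix(f)$. We therefore have:

\begin{lem}\label{lem:BK}
If $G$ acts on $\Sph$ and preserves the orientation, then each
component of $\Supp(G)$ is invariant under $G$.
\end{lem}

\begin{defn}
A group is \emph{stiff} if all its actions on the circle are trivial.
\end{defn}

A group which is generated by stiff subgroups is stiff. A stiff group
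is perfect, since every non-trivial abelian group has a non-trivial
action by rotations. In particular, its actions on $\Sph$ preserve the
orientation.

We say that an action of $G$ on a domain $U$ \emph{lifts} if there is
an action of $G$ on $\tilde{U}$ for which the covering map is
equivariant. This is the case when $G$ fixes a point $x \in U$: choose
a point $\tilde{x}$ above $x$, and take the lifts which fix $\tilde{x}$.
The next lemma is our substitute for the boundary argument of
\cite{KP98}.

\begin{lem}\label{lem:main}
Let $G$ be a stiff group acting on $\Sph$ and let $U$ be an invariant
domain. If the action on $U$ lifts, then $\bd{U} \subset \Fix(G)$.
\end{lem}

\begin{proof}
We first show that $G$ preserves each component of $\Sph \setminus U$.
If there are at most two components, this holds because $G$ is perfect.
Otherwise $\pi_{1}(U)$ is not abelian, and by Theorem~\ref{thm:Nielsen}
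the lifted action induces an action on the circle
$\partial\mathbb{H}^{2}$, which must be trivial. A covering
transformation is determined by its restriction to this circle. Hence
the lifted action commutes with the covering transformations, and $G$
acts trivially on $H_{1}(U;\Z)$. By Alexander duality, $H_{1}(U;\Z)$ is
the group of locally constant functions
$\varphi : \Sph \setminus U \to \Z$, modulo constants. So
$\varphi \circ g - \varphi$ is constant for every such $\varphi$ and
every $g \in G$, and this constant is zero because $\varphi$ is
bounded. Thus $G$ preserves each open and closed subset of the compact
set $\Sph \setminus U$, and therefore each component.

Let $C$ be one of these components. If $C$ is a point, it is fixed. If
not, $G$ acts on the circle of prime ends of $\Sph \setminus C$. This
action is trivial, so $\bd{C} \subset \Fix(G)$ by
Theorem~\ref{thm:prime}.
\end{proof}

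\begin{cor}\label{cor:nested}
Consider commuting actions of two stiff groups $G$ and $G'$ on $\Sph$.
If a component $U$ of $\Supp(G)$ meets a component $U'$ of $\Supp(G')$,
then $U \subset U'$ or $U' \subset U$.
\end{cor}

\begin{proof}
Suppose that $U \not\subset U'$. Then $U$ contains a point of
$\bd{U'}$, and this point is fixed by $G'$. As $G'$ permutes the
components of $\Supp(G)$, it preserves $U$, and its action on $U$
lifts. By Lemma~\ref{lem:main}, $\bd{U} \subset \Fix(G')$. So the
connected set $U'$ does not meet $\bd{U}$, and $U' \subset U$.
\end{proof}

\begin{cor}\label{cor:generators}
Consider commuting actions on $\Sph$ of two groups
\begin{equation*}
    G = \langle N_{1}, \dotsc, N_{k} \rangle \quad \text{and} \quad
    G' = \langle N'_{1}, \dotsc, N'_{l} \rangle ,
\end{equation*}
where the subgroups $N_{i}$ and $N'_{j}$ are stiff. Let $U$ be a
component of both $\Supp(G)$ and $\Supp(G')$. Then one of the subgroups
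$N_{i}$, $N'_{j}$ has no fixed point in $U$.
\end{cor}

\begin{proof}
Let $x \in U$. Among the components of the sets $\Supp(N_{i})$ and
$\Supp(N'_{j})$, those which contain $x$ form a finite, non-empty
family of subsets of $U$. Let $V$ be a maximal member of this family.
By symmetry, we may assume that it is a component of $\Supp(N_{i})$.

Suppose that $V \ne U$, and let $y \in U \cap \bd{V}$. Since $y$ is not
fixed by $G'$, it lies in a component $V'$ of some $\Supp(N'_{j})$.
This component meets $V$ and is not contained in $V$. By
Corollary~\ref{cor:nested}, it contains $V$ strictly, which contradicts
the choice of $V$. Hence $V = U$.
\end{proof}

\begin{cor}\label{cor:cocompact}
Let $G$ be a finitely presented stiff group acting on $\Sph$, and let
$U$ be a component of $\Supp(G)$. Then some compact subset of $U$ meets
the orbit of every point of $U$.
\end{cor}

\begin{proof}
We may assume that $U \ne \Sph$. By Lemma~\ref{lem:BK}, $G$ preserves
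$U$. It fixes $\bd{U}$ pointwise, and hence fixes each end of $U$. We
work from now on in the sphere $U^{*}$, where $\Fix(G)$ is exactly the
set of ends $E$.

Let $S$ be a finite symmetric generating set of $G$, and choose a
finite presentation in which each relator is a product
$r = s_{1} \dotsm s_{k}$ of elements of $S$. Let $x_{0} \in U$ and, for
$s \in S$, let $\alpha_{s}$ be a path in $U$ from $x_{0}$ to $s(x_{0})$.
Each relator defines a loop
\begin{equation*}
    \alpha_{r} = \alpha_{s_{1}} \cdot s_{1}(\alpha_{s_{2}}) \cdot
    \dotsb \cdot s_{1} \dotsm s_{k-1}(\alpha_{s_{k}}).
\end{equation*}

Let $p \in E$. Choose an open disc $D$, relatively compact in the plane
$U^{*} \setminus \set{p}$, which contains all the $\alpha_{s}$ and all
the $\alpha_{r}$. The invariant open set
\begin{equation*}
    W = \bigcup_{g \in G} g(D)
\end{equation*}
is connected, because $s(D)$ meets $D$ for each $s \in S$. Fix a point
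$\tilde{x}_{0}$ above $x_{0}$ in the universal cover of $W$. Let
$\tilde{s}$ be the lift of $s$ which sends $\tilde{x}_{0}$ to the
endpoint of the lift of $\alpha_{s}$ issued from $\tilde{x}_{0}$. For
each relator $r$, the loop $\alpha_{r}$ is contractible in
$D \subset W$. So the covering transformation
$\tilde{s}_{1} \dotsm \tilde{s}_{k}$ fixes $\tilde{x}_{0}$, and is the
identity. Thus the action on $W$ lifts, and Lemma~\ref{lem:main} gives
$\bd{W} \subset E$. Since $U$ is connected and meets $W$, we get
$U \subset W$. In other words, the neighbourhood
$B_{p} = U^{*} \setminus \clo{D}$ of $p$ does not contain the orbit of
any point of $U$.

As $E$ is compact and totally disconnected, we can divide it into
disjoint compact sets $E_{1}, \dotsc, E_{m}$, with disjoint open
neighbourhoods $V_{1}, \dotsc, V_{m}$, such that each $V_{j}$ lies in
some $B_{p}$. The set
\begin{equation*}
    V'_{j} = V_{j} \cap \bigcap_{s \in S} s^{-1}(V_{j})
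\end{equation*}
is again an open neighbourhood of $E_{j}$, and no generator sends a
point of $V'_{j}$ into $V'_{i}$ when $i \ne j$. An orbit contained in
$V'_{1} \cup \dotsb \cup V'_{m}$ is therefore contained in a single
$V'_{j}$, and cannot be the orbit of a point of $U$. The complement of
$V'_{1} \cup \dotsb \cup V'_{m}$ is the required compact set.
\end{proof}


\section{Proof of the main theorem}

The construction starts from a torsion-free stiff group which is small
enough to be exponentially distorted in a larger group. We shall use
freely the standard properties of amalgamated products and HNN
extensions \cite{LS77}: the factors embed, the result is torsion-free
if the factors are, and it is finitely presented if the factors are
finitely presented and the identified subgroups are finitely generated.

\begin{lem}\label{lem:Gamma}
There exists a finitely presented torsion-free group $\Gamma$, with a
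normal subgroup $A \simeq \Z^{n}$, such that:
\begin{enumerate}
    \item $\Gamma / A$ is the alternating group $\Alt(6)$,
    \item $\Gamma$ is stiff,
    \item every finite orbit of an action of $\Gamma$ on $\Sph$ is a
    fixed point.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\Alt(6) = F/R$, where $F$ is a free group of finite rank. The
group $\Gamma_{0} = F/[R,R]$ is torsion-free; this is the construction
of Auslander and Kuranishi \cite{AK57}. It contains the finitely
generated abelian group $L = R/[R,R]$ as a normal subgroup of finite
index. Let
\begin{equation*}
    \Gamma = [\Gamma_{0}, \Gamma_{0}], \qquad A = \Gamma \cap L .
\end{equation*}
Since $\Alt(6)$ is perfect, both $\Gamma$ and $[\Gamma,\Gamma]$ map
onto it. This gives (1), and shows that $\Gamma$ is finitely presented.
It also shows that $\Gamma_{0}/[\Gamma,\Gamma]$ is a quotient of $L$,
and so is abelian. Hence $\Gamma$ is perfect.

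An action of $\Gamma$ on the circle preserves the orientation, and
preserves a probability measure because $\Gamma$ is amenable. The
rotation number is then a homomorphism. It vanishes since $\Gamma$ is
perfect, so the support of the measure is fixed pointwise, and the
image of $\Gamma$ is left-orderable. A non-trivial, finitely generated,
amenable, left-orderable group maps onto $\Z$ \cite{Mor06}. The image
of $\Gamma$ is thus trivial, which proves (2).

Suppose that an action on $\Sph$ has a finite orbit $O$ which is not a
point. As $\Gamma$ is perfect, $O$ has at least three points. Choose a
maximal family, possibly empty, of disjoint, essential, non-peripheral,
pairwise non-isotopic simple closed curves in $\Sph \setminus O$ which
is invariant up to isotopy. The dual graph of this family is a finite
tree, and the perfect group $\Gamma$ fixes one of its vertices. This
vertex corresponds to a sphere $\Sigma$ with at least three punctures,
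and we let $Q$ be the image of $\Gamma$ in the mapping class group of
$\Sigma$. Since $\Gamma$ is transitive on $O$, the group $Q$ is
transitive on the punctures of $\Sigma$, and so is not trivial. By
maximality, it is irreducible.

An irreducible subgroup of a mapping class group is finite, or is
virtually infinite cyclic, or contains a non-abelian free group
\cite{Iva92}. The last case is excluded because $Q$ is virtually
abelian, and the second one because $Q$ is perfect. By Kerckhoff's
theorem \cite{Ker83}, the finite group $Q$ is realized by conformal
automorphisms of a punctured sphere, so it embeds in $SO(3)$. Being
perfect and non-trivial, it is isomorphic to $\Alt(5)$. The image of
$A$ in $Q$ is abelian and normal, hence trivial. This makes $\Alt(5)$ a
quotient of $\Alt(6)$, which is absurd.
\end{proof}

The next lemma is a variant of a classical construction of Rabin
\cite{Rab58}.

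\begin{lem}\label{lem:embedding}
Let $P$ be a finitely presented torsion-free group and let
$w \in P \setminus \set{1}$. Then $P$ embeds in a finitely presented
torsion-free group which is the normal closure of $w$ and has no proper
subgroup of finite index.
\end{lem}

\begin{proof}
Higman's group \cite{Hig51}
\begin{equation*}
    H = \langle a,b,c,d \mid bab^{-1} = a^{2},\; cbc^{-1} = b^{2},\;
    dcd^{-1} = c^{2},\; ada^{-1} = d^{2} \rangle
\end{equation*}
is torsion-free and has no proper subgroup of finite index, and its
subgroup $\langle a, c \rangle$ is free of rank two. The relations show
that $H$ is the normal closure of $a$.

Let $x_{1}, \dotsc, x_{k}$ generate $P$. The free product
$P * \langle z \rangle$ is generated by $y_{0} = z$ and the elements
$y_{i} = zx_{i}$, and each subgroup $\langle w, y_{i} \rangle$ is free
of rank two. For $i = 0, \dotsc, k$, amalgamate a copy of $H$ along
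this subgroup, by identifying $a$ with $w$ and $c$ with $y_{i}$. The
resulting group is generated by these copies of $H$, and so has the
required properties.
\end{proof}

We now fix an element $w \in \Gamma \setminus \set{1}$, and apply
Lemma~\ref{lem:embedding} to the HNN extension
\begin{equation*}
    \langle \Gamma, t \mid tat^{-1} = a^{2} \text{ for all } a \in A \rangle .
\end{equation*}
\emph{The group obtained in this way is denoted by $M$ in the rest of
the paper.} It is finitely presented and torsion-free, and all its
actions on finite sets are trivial. It is generated by finitely many
conjugates of $\Gamma$, and hence is stiff. Let $|\cdot|_{A}$ and
$|\cdot|_{M}$ be word lengths in $A$ and in $M$. Writing the
coordinates of $a \in A$ in base two, we find a constant $c$ such that
\begin{equation}\label{eq:distortion}
    |a|_{M} \le c \log (2 + |a|_{A}) \quad \text{for all } a \in A .
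\end{equation}

The following lemma serves only to exclude actions whose support is the
whole sphere. It uses a theorem of Jiang, Wang and Zhang
\cite[Theorem 1.1]{JWZ11}: if $\phi$ is a continuous self-map of a
compact connected surface $\Sigma$ with non-empty boundary and
$\chi(\Sigma) < 0$, and if $\phi(y) = y$, then the index of the Nielsen
class of $y$ is at most $1 - r$, where $r$ is the rank of the subgroup
of $\pi_{1}(\Sigma,y)$ fixed by $\phi_{*}$.

\begin{lem}\label{lem:sphere}
Suppose that $M$ acts on $\Sph$ with $\Fix(M) = \emptyset$. Then every
action of $\Gamma$ on $\Sph$ which commutes with this action has a
fixed point.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:Gamma}, it is enough to show that
$\Fix(A) \ne \emptyset$. Suppose the contrary. Adding the generators of
$A$ one at a time, we find a subgroup $B \subset A$ and an element
$h \in A$ such that $K = \Fix(B)$ is not empty and contains no fixed
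point of $h$. The sets $K$ and $\Fix(h)$ are compact, and invariant
under $M$ and $h$. By the Lefschetz theorem, $\Fix(h)$ is not empty. It
meets finitely many components of $\Sph \setminus K$, so each of these
is invariant under $M$ and $h$. Let $U$ be one of them.

No component $C$ of $\Sph \setminus U$ is invariant under $M$, since
Lemma~\ref{lem:main}, applied to $\Sph \setminus C$, would give a fixed
point of $M$. Now, by the Cartwright--Littlewood theorem \cite{CL51},
an orientation-preserving homeomorphism of the plane has a fixed point
in each invariant non-separating continuum. Removing from $\Sph$ a
point of $\Fix(h) \cap U$, we see that if $C$ is invariant under $h$,
then it meets $\Fix(h)$. It then contains one of the finitely many
components of $\Sph \setminus K$ which meet $\Fix(h)$. So the
components $C$ invariant under $h$ form a finite set. This set is
permuted by $M$, and must therefore be empty. Consequently, the set $E$
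of ends of $U$ is infinite, and $h$ fixes none of its points.

We claim that for some $y \in \Fix(h) \cap U$, the automorphism $h_{*}$
fixes no non-trivial element of $\pi_{1}(U,y)$. If not, each such $y$
is the base point of a loop $\gamma_{y}$ which is not contractible in
$U$ and is homotopic to $h(\gamma_{y})$, with base point fixed. The
same loop, conjugated by a short path, can be used for all fixed points
near $y$. As $\Fix(h) \cap U$ is compact, we may assume that all the
loops $\gamma_{y}$ lie in one compact subset of $U$. In the sphere
$U^{*}$, cover $E$ by the interiors of disjoint closed discs
$\delta_{1}, \dotsc, \delta_{m}$, each of which meets $E$. If they are
small enough, then $m \ge 3$, they do not meet the loops $\gamma_{y}$,
and $h(\delta_{j}) \cap \delta_{j} = \emptyset$ for all $j$. Let
$\Sigma$ be the complement of their interiors, and let
$\rho : U \to \Sigma$ be a retraction which sends $U \cap \delta_{j}$
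to the boundary of $\delta_{j}$. The map
\begin{equation*}
    \phi = \rho \circ h : \Sigma \to \Sigma
\end{equation*}
has the same fixed points as $h$ in $U^{*}$, and coincides with $h$
near them. The sum of the indices of its Nielsen classes is thus $2$.
But $\phi_{*}$ fixes the non-trivial class of $\gamma_{y}$ in
$\pi_{1}(\Sigma,y)$, for each fixed point $y$. By the theorem quoted
above, no Nielsen class has positive index. This contradiction proves
the claim.

Let $y$ be given by the claim, and let $\tilde{h}$ be the lift of $h$
to $\tilde{U}$ which fixes a point $\tilde{y}$ above $y$. It commutes
with no non-trivial covering transformation. The Nielsen classes of $h$
in $U$ are open subsets of the compact set $\Fix(h) \cap U$, so they
are finite in number, and $M$ preserves each of them. Hence each
$g \in M$ has a lift $\tilde{g}$ such that $\tilde{g}(\tilde{y})$ is
fixed by $\tilde{h}$. Then $\tilde{g}\tilde{h}\tilde{g}^{-1}$ and
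$\tilde{h}$ are lifts of $h$ with a common fixed point, so they are
equal. Thus each $g \in M$ has exactly one lift which commutes with
$\tilde{h}$, and the action of $M$ on $U$ lifts. By
Lemma~\ref{lem:main}, $M$ fixes every point of the non-empty set
$\bd{U}$, contrary to the hypothesis.
\end{proof}

\begin{prop}\label{prop:displace}
Consider an action of $M$ on $\Sph$ and a homeomorphism $q$ of $\Sph$.
If the action commutes with its conjugate by $q$, then no component of
$\Supp(M)$ is invariant under $q$.
\end{prop}

\begin{proof}
For $g \in M$ write $g' = qgq^{-1}$, and let $M'$, $\Gamma'$ and $A'$
denote the groups $M$, $\Gamma$ and $A$ with this conjugate action.
Suppose that $q(U) = U$ for some component $U$ of $\Supp(M)$. Then $U$
is also a component of $\Supp(M')$. By Corollary~\ref{cor:generators},
a conjugate of $\Gamma$ in $M$, or a conjugate of $\Gamma'$ in $M'$,
has no fixed point in $U$. Since $U$ is invariant under $M$ and $q$, it
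follows that neither $\Gamma$ nor $\Gamma'$ has a fixed point in $U$.
Thus $U$ is a component of $\Supp(\Gamma)$ and of $\Supp(\Gamma')$.
Lemma~\ref{lem:sphere} shows that $U \ne \Sph$, so $U$ is not compact.

By Corollary~\ref{cor:cocompact}, and because $A$ has finite index in
$\Gamma$, there is an open set $D$, relatively compact in $U$, whose
images under $A$ cover $U$, as do its images under $A'$. For $x \in U$,
let
\begin{equation*}
    \ell(x) = \min \set{|a|_{A} ;\; x \in a(D)}, \qquad
    \ell'(x) = \min \set{|a|_{A} ;\; x \in a'(D)} .
\end{equation*}
By compactness, there is an integer $k$ such that, for each generator
$s$ of $M$ or inverse of a generator,
\begin{equation*}
    s'(D) \subset \bigcup_{|a|_{A} \le k} a(D) \quad \text{and} \quad
    s(D) \subset \bigcup_{|a|_{A} \le k} a'(D) .
\end{equation*}
The two actions commute, so an induction on $|g|_{M}$ gives
\begin{equation*}
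    g'(D) \subset \bigcup_{|a|_{A} \le k|g|_{M}} a(D) \quad \text{and} \quad
    g(D) \subset \bigcup_{|a|_{A} \le k|g|_{M}} a'(D)
\end{equation*}
for all $g \in M$. Applying this to the elements $g \in A$ and using
\eqref{eq:distortion}, we obtain
\begin{equation*}
    \ell(x) \le kc \log (2 + \ell'(x)) \quad \text{and} \quad
    \ell'(x) \le kc \log (2 + \ell(x))
\end{equation*}
for all $x \in U$. Hence $\ell$ is bounded, and $U$ is covered by
finitely many of the sets $a(D)$. These sets are relatively compact in
$U$, so $U$ is compact, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Take four copies $M_{i}$ of $M$, indexed by $i \in \Z/4\Z$, and let
$q_{i}$ be the copy of $w$ in $M_{i+1}$. Let $G_{0}$ be the quotient of
the free product of the $M_{i}$ by the relations
\begin{equation}\label{eq:relations}
    [M_{i},\, q_{i} M_{i} q_{i}^{-1}] = 1, \qquad
    [M_{i},\, q_{i}^{2}] = 1 \qquad (i \in \Z/4\Z).
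\end{equation}
It is enough to impose them on generators, so $G_{0}$ is finitely
presented.

To see that $G_{0}$ is non-trivial and torsion-free, we decompose it as
in \cite{Hig51}. Consider the semi-direct product
$(M_{i} \times M_{i}) \rtimes \Z$, in which the generator of $\Z$
exchanges the two factors, and identify $M_{i}$ with the first factor.
Identifying this generator with $q_{i}$, we form the torsion-free group
\begin{equation*}
    P_{i} = \bigl( (M_{i} \times M_{i}) \rtimes \Z \bigr) *_{\Z} M_{i+1} .
\end{equation*}
It is the quotient of $M_{i} * M_{i+1}$ by the relations
\eqref{eq:relations} of index $i$, and $M_{i} \cap M_{i+1} = \set{1}$
in $P_{i}$. By the normal form theorem for amalgamated products,
$M_{1}$ and $M_{3}$ generate their free product in
$P_{1} *_{M_{2}} P_{2}$, and also in $P_{3} *_{M_{4}} P_{4}$. Therefore
\begin{equation*}
    G_{0} = (P_{1} *_{M_{2}} P_{2}) *_{M_{1} * M_{3}} (P_{3} *_{M_{4}} P_{4}) .
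\end{equation*}
This group is torsion-free and contains each $M_{i}$.

Consider now an action of $G_{0}$ on $\Sph$. We claim that
$\Fix(q_{i}) \subset \Fix(M_{i})$. Otherwise $q_{i}$ fixes a point $x$
in some component $U$ of $\Supp(M_{i})$. Since $q_{i}^{2}$ commutes
with $M_{i}$ and fixes $x$, we have $q_{i}^{2}(U) = U$. The set
$q_{i}(U)$ is a component of $\Supp(q_{i}M_{i}q_{i}^{-1})$ and contains
$x$. By Corollary~\ref{cor:nested},
\begin{equation*}
    U \subset q_{i}(U) \quad \text{or} \quad q_{i}(U) \subset U .
\end{equation*}
Applying $q_{i}$ to either inclusion gives the other one. So
$q_{i}(U) = U$, which contradicts Proposition~\ref{prop:displace}.

As $q_{i} \in M_{i+1}$, the claim gives
\begin{equation*}
    \Fix(M_{1}) \supset \Fix(M_{2}) \supset \Fix(M_{3}) \supset
    \Fix(M_{4}) \supset \Fix(M_{1}) ,
\end{equation*}
so the four groups have the same support. By Lemma~\ref{lem:BK}, the
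element $q_{1} \in M_{2}$ preserves each component of
$\Supp(M_{2}) = \Supp(M_{1})$. By Proposition~\ref{prop:displace}, it
preserves none. The common support is thus empty, and the action is
trivial.
\end{proof}

\begin{cor}\label{cor:plane}
Every action of $G_{0}$ on the plane, on the closed disc or on a domain
of the sphere is trivial.
\end{cor}

\begin{proof}
An action on a domain $U$ extends to the sphere $U^{*}$. An action on
the closed disc is determined by its restriction to the interior.
\end{proof}


\section{Actions on other surfaces}

The surfaces considered here are connected. They may be non-compact or
non-orientable, and they may have a boundary. Such a surface has
\emph{finite genus} if its interior embeds in a closed surface. The end
compactification of the interior is then a closed surface \cite{Ric63}.

When an action on the torus is lifted to the plane, a central extension
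appears. We deal with it by the doubling trick of Baumslag, Dyer and
Heller \cite{BDH80}. Consider the HNN extension
\begin{equation*}
    G_{1} = \langle G_{0} \times G_{0},\, u \mid u(g,1)u^{-1} = (g,g)
    \text{ for all } g \in G_{0} \rangle ,
\end{equation*}
which is finitely presented and torsion-free.

\begin{lem}\label{lem:central}
Every central extension of $G_{1}$ splits over the subgroup
$\set{1} \times G_{0}$.
\end{lem}

\begin{proof}
For $g \in G_{0}$, let $\tilde{g}$ be a lift of $(g,1)$. If $v$ is a
lift of an element of $\set{1} \times G_{0}$, then
$g \mapsto [\tilde{g}, v]$ is a homomorphism from $G_{0}$ to the centre
of the extension. It is trivial, because $G_{0}$ is generated by
perfect groups. So $v$ commutes with every $\tilde{g}$.

Let $\tilde{u}$ be a lift of $u$. The element
$\sigma(g) = \tilde{u}\tilde{g}\tilde{u}^{-1}\tilde{g}^{-1}$ does not
depend on the choice of $\tilde{g}$, and is a lift of $(1,g)$. For
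$g, h \in G_{0}$, we have
\begin{equation*}
    \sigma(gh) = \sigma(g)\, \tilde{g}\, \sigma(h)\, \tilde{g}^{-1}
    = \sigma(g)\, \sigma(h) . \qedhere
\end{equation*}
\end{proof}

\begin{cor}\label{cor:surfaces}
Every finitely presented torsion-free group $P$ embeds in a
non-trivial, finitely presented, torsion-free group $G$ all of whose
actions on connected surfaces of finite genus are trivial.
\end{cor}

\begin{proof}
Let $v$ be a non-trivial element of
$\set{1} \times G_{0} \subset G_{1}$. By Lemma~\ref{lem:embedding}, the
group $P * G_{1}$ embeds in a finitely presented torsion-free group $G$
which is the normal closure of $v$ and has no proper subgroup of finite
index. Let $G$ act on a surface $S$ of finite genus. It is enough to
show that $v$ acts trivially.

We first replace $S$ by its interior. If $S$ is not orientable, we pass
to the orientation covering, on which each homeomorphism has a unique
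orientation-preserving lift. We then extend the action to the end
compactification. So we may assume that $S$ is closed and orientable.
If $S$ is a sphere, the subgroup $\set{1} \times G_{0}$ acts trivially,
as was shown in section 3.

Otherwise, the universal cover of $S$ is a plane. The group of outer
automorphisms of $\pi_{1}(S)$ is residually finite \cite{Gro74}, so the
image of $G$ in this group is trivial. Hence each $g \in G$ has a lift
$\tilde{g}$ which commutes with the covering transformations. The pairs
$(g, \tilde{g})$ form a central extension of $G$ by the centre of
$\pi_{1}(S)$, and this extension acts on the plane. By
Lemma~\ref{lem:central}, the action of $\set{1} \times G_{0}$ on $S$
lifts to an action on the plane, which is trivial by
Corollary~\ref{cor:plane}.
\end{proof}

\begin{rem}
The hypothesis on the genus cannot be removed. Every finitely generated
group is a quotient of the fundamental group of a closed surface, and
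acts freely on the corresponding covering space, which is a connected
surface.
\end{rem}

\begin{rem}
The results of section 2 hold for all stiff groups, finitely presented
in the case of Corollary~\ref{cor:cocompact}. However,
Proposition~\ref{prop:displace} needs the estimate
\eqref{eq:distortion} on a subgroup of finite index of a stiff group,
and such an estimate forces polynomial growth. For this reason, the
proof does not decide whether every subgroup of finite index in
$SL_{n}(\Z)$, for $n$ large, has only finite actions on the plane. Nor
does it decide whether the virtually abelian group $\Gamma$ itself has
a non-trivial action on the plane.
\end{rem}


\begin{thebibliography}{99}

\bibitem{AK57}
L. Auslander and M. Kuranishi, \emph{On the holonomy group of locally
Euclidean spaces}, Ann. of Math. \textbf{65} (1957), 411--415.

\bibitem{BDH80}
G. Baumslag, E. Dyer and A. Heller, \emph{The topology of discrete
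groups}, J. Pure Appl. Algebra \textbf{16} (1980), 1--47.

\bibitem{BW23}
J. Bavard and A. Walker, \emph{Two simultaneous actions of big mapping
class groups}, Trans. Amer. Math. Soc. \textbf{376} (2023);
arXiv:1806.10272.

\bibitem{BV11}
M. Bridson and K. Vogtmann, \emph{Actions of automorphism groups of
free groups on homology spheres and acyclic manifolds}, Comment. Math.
Helv. \textbf{86} (2011), 73--90.

\bibitem{BFH22}
A. Brown, D. Fisher and S. Hurtado, \emph{Zimmer's conjecture:
subexponential growth, measure rigidity, and strong property (T)}, Ann.
of Math. \textbf{196} (2022), 891--940.

\bibitem{BK84}
M. Brown and J. M. Kister, \emph{Invariance of complementary domains of
a fixed point set}, Proc. Amer. Math. Soc. \textbf{91} (1984), 503--504.

\bibitem{Cal04}
D. Calegari, \emph{Circular groups, planar groups, and the Euler
class}, Geom. Topol. Monogr. \textbf{7} (2004), 431--491.

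\bibitem{CC15}
J. Cantwell and L. Conlon, \emph{Hyperbolic geometry and homotopic
homeomorphisms of surfaces}, Geom. Dedicata \textbf{177} (2015), 27--42.

\bibitem{CL51}
M. L. Cartwright and J. E. Littlewood, \emph{Some fixed point
theorems}, Ann. of Math. \textbf{54} (1951), 1--37.

\bibitem{Gro74}
E. K. Grossman, \emph{On the residual finiteness of certain mapping
class groups}, J. London Math. Soc. (2) \textbf{9} (1974), 160--164.

\bibitem{Hig51}
G. Higman, \emph{A finitely generated infinite simple group}, J. London
Math. Soc. \textbf{26} (1951), 61--64.

\bibitem{Hyd19}
J. Hyde, \emph{The group of boundary fixing homeomorphisms of the disc
is not left-orderable}, Ann. of Math. \textbf{190} (2019), 657--661.

\bibitem{Iva92}
N. V. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl.
Math. Monogr. 115, Amer. Math. Soc., 1992.

\bibitem{JWZ11}
B. Jiang, S. Wang and Q. Zhang, \emph{Bounds for fixed points and fixed
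subgroups on surfaces and graphs}, Algebr. Geom. Topol. \textbf{11}
(2011), 2297--2318.

\bibitem{Ker83}
S. Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math.
\textbf{117} (1983), 235--265.

\bibitem{Ker19}
B. von Ker\'ekj\'art\'o, \emph{\"Uber die periodischen Transformationen
der Kreisscheibe und der Kugelfl\"ache}, Math. Ann. \textbf{80} (1919),
36--38.

\bibitem{KP98}
B. Kolev and M.-C. P\'erou\`eme, \emph{Recurrent surface
homeomorphisms}, Math. Proc. Cambridge Philos. Soc. \textbf{124}
(1998), 161--168.

\bibitem{LeR11}
F. Le Roux, \emph{Free planar actions of the Klein bottle group}, Geom.
Topol. \textbf{15} (2011), 1545--1567.

\bibitem{LS77}
R. Lyndon and P. Schupp, \emph{Combinatorial group theory}, Springer,
1977.

\bibitem{Mat82}
J. Mather, \emph{Topological proofs of some purely topological
consequences of Carath\'eodory's theory of prime ends}, in Selected
Studies, North-Holland, 1982, 225--255.

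\bibitem{Mor06}
D. Witte Morris, \emph{Amenable groups that act on the line}, Algebr.
Geom. Topol. \textbf{6} (2006), 2509--2518.

\bibitem{Rab58}
M. O. Rabin, \emph{Recursive unsolvability of group theoretic
problems}, Ann. of Math. \textbf{67} (1958), 172--194.

\bibitem{Ric63}
I. Richards, \emph{On the classification of noncompact surfaces},
Trans. Amer. Math. Soc. \textbf{106} (1963), 259--269.

\bibitem{Wit94}
D. Witte, \emph{Arithmetic groups of higher $\mathbb{Q}$-rank cannot
act on $1$-manifolds}, Proc. Amer. Math. Soc. \textbf{122} (1994),
333--340.

\end{thebibliography}

\end{document}
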